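# Probabilistic bisimilarity distances: exact computation in polynomial time and approximation in strongly polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bacci et al. compute the bisimilarity distances of a probabilistic automaton by policy iteration, which takes exponential time in the worst case. We show that the distances can be computed exactly in polynomial time for every discount factor $\lambda\in(0,1]$. We also approximate them to relative error $\varepsilon$ with $\mathrm{poly}(N,\log(1/\varepsilon))$ arithmetic operations, where $N$ counts states and transitions. This bound does not depend on the probabilities or on $\lambda$.

We build on OpenAI's recent algorithm for $\ell_\infty$-contractions, which locates a fixed point in time polynomial in $\log(1/\gamma)$, where $\gamma$ is the contraction gap. Our main technical result reduces this to $\log\log(1/\gamma)$ for monotone maps that commute with translation and scaling.

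## 1. Previous and new results

A probabilistic automaton has a finite set $S$ of labelled states and, for each state $s$, a nonempty finite set $\delta(s)$ of distributions on $S$. Let $\Omega(\mu,\nu)$ be the polytope of couplings of $\mu$ and $\nu$, and put
$$\mathcal K(x)(\mu,\nu)=\min_{\omega\in\Omega(\mu,\nu)}\sum_{u,v}\omega(u,v)\,x(u,v).$$
For $\lambda\in(0,1]$, the *bisimilarity distance* $d$ of Deng et al. [DCPP] is the least fixed point in $[0,1]^{S\times S}$ of the following map. Its value at $(s,t)$ is $1$ if the labels differ, and otherwise
$$\lambda\max\Big\{\max_{\mu\in\delta(s)}\min_{\nu\in\delta(t)}\mathcal K(x)(\mu,\nu),\ \max_{\nu\in\delta(t)}\min_{\mu\in\delta(s)}\mathcal K(x)(\mu,\nu)\Big\}.$$

We use three parameters:

- $N=|S|+\sum_s|\delta(s)|$.
- For rational input, $L$ is its binary length, including $\lambda$.
- $p$ is the least positive number of the form $\mu(S_1)-\nu(S_2)$, over transitions $\mu,\nu$ and sets $S_1,S_2\subseteq S$.

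An *operation* is a bit operation, or one of $+,-,\times,\div$ or a comparison on real numbers. Throughout, $0<\varepsilon\le1/2$ is rational.

### Previous results

For Markov chains, Chen, van Breugel and Worrell [CBW] gave a polynomial algorithm. For probabilistic automata, Fu [Fu] obtained polynomial time for fixed $\lambda<1$, and placed the undiscounted threshold problem in NP ∩ coNP. Van Breugel and Worrell [BW] placed the problem in PPAD. Bacci et al. [B+] described $d$ by a simple stochastic game of exponential size and gave an exponential-time policy iteration algorithm.

For a fixed discount, strongly polynomial bounds are known for turn-based stochastic games [HMZ] and for classes of robust Markov decision processes [ZY]. Suilen and Pérez [SP] reduce bisimulation metrics to robust Markov decision processes.

In 2026, Soleymani and Farina [SF] solved $\ell_\infty$-contractions in quasipolynomial time. OpenAI [O] then gave a polynomial algorithm for them, explained by Fearnley [Fe], and a strongly polynomial algorithm for linear programming. These are the strongest available tools, and we use them as black boxes.

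### New results

**Theorem 1 (exact computation).** Let $\lambda\in(0,1]$ be part of the input.

(a) For rational input, $d$ can be computed exactly in time polynomial in $L$.

(b) For arbitrary real input, $d$ can be computed exactly with $\mathrm{poly}(N,\log\kappa)$ operations, where $\kappa=\min\{1/(1-\lambda),\,1/p\}$ and $1/0=\infty$.

**Theorem 2 (strongly polynomial approximation).** For arbitrary real probabilities and $\lambda\in(0,1]$, a deterministic algorithm computes $y$ with $(1-\varepsilon)d\le y\le(1+\varepsilon)d$ using $\mathrm{poly}(N,\log(1/\varepsilon))$ operations. On rational input, all intermediate numbers have length $\mathrm{poly}(L,\log(1/\varepsilon))$.

A *floating-point number* is a number $a2^e$ with the integers $a,e$ written in binary. A *sparse number* is an explicit sum of terms $\pm2^e$ with the exponents written in binary.

**Theorem 3 (succinct input).** Suppose that $\lambda$ and all probabilities are given as sparse integers over a common sparse integer denominator. Then floating-point approximations of $d$ with relative error $\varepsilon$ can be computed in time polynomial in the length of this description and in $\log(1/\varepsilon)$.

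Thus Theorem 3 allows probabilities, biases and values of $1-\lambda$ that are doubly exponentially small.

We have not seen Theorem 1(a) stated, but it also follows fairly directly from the contraction algorithm, so most of the credit for it belongs to [O]. That direct route uses a contraction gap of $2^{-\mathrm{poly}(L)}$. Its operation bound therefore grows polynomially with $L$, even for constant accuracy. Theorems 1(b), 2 and 3 go beyond that benchmark. The last two rest on a new fixed-point theorem, Theorem 4. Section 7 applies the same theorem to concurrent stochastic games.

We do not obtain an *exact* algorithm with $\mathrm{poly}(N)$ operations on all inputs.

## 2. Tools

Unmarked norms are maximum norms. We use the following known results.

**Fact A** ([O], as presented in [Fe, Theorem 4.1]). Given an evaluation oracle for a contraction $G:[0,1]^n\to[0,1]^n$ with factor $c<1$, one can deterministically find $x$ with $\|G(x)-x\|\le\eta$. The time and number of queries are polynomial in $n$, $\log(1/\eta)$ and $\log(1/(1-c))$.

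**Fact B** ([O]; see also [LP]). Linear programs with real data can be solved with a number of operations polynomial in the numbers of variables and constraints. We need this only for Theorem 1(b).

**Fact C** [LLL]. Given $a\in\mathbb Q^s$ and rational $\xi\in(0,1)$, one can find in polynomial time an integer $1\le q\le2^{s^2}\xi^{-s}$ and $u\in\mathbb Z^s$ with $\|qa-u\|\le\xi$.

**Fact D** ([Co]; see [B+, Section 4]). The value of a finite turn-based stochastic reachability game is the least fixed point of its optimality operator. Both players have positional strategies that are optimal from every vertex.

**Fact E** (forest formula, [FW, Chapter 6]). Consider an absorbing Markov chain, with parallel edges allowed. A *forest* chooses one outgoing edge at each transient state without creating a cycle. Its weight is the product of the chosen probabilities. The probability of absorption at $z$ from $i$ is the total weight of the forests in which $i$ leads to $z$, divided by the total weight of all forests.

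We first allow inexact evaluation in Fact A.

**Lemma 2.1.** Let $G:[0,1]^n\to[0,1]^n$ be monotone and nonexpansive. One can find a dyadic $x$ with $\|G(x)-x\|\le\eta$ in time $\mathrm{poly}(n,\log(1/\eta))$, given a deterministic routine that approximates $G$ at dyadic points to polynomially many bits.

*Proof.* Let $h$ be the largest power of two with $h\le\eta/6$. Extend $G$ to $\mathbb R^n$ by clipping its argument to the cube. For a function $f$ on the grid $h\mathbb Z^n$, put
$$\hat f(x)=\int_0^1f\big(h\lfloor x/h+u\mathbf 1\rfloor\big)\,du .$$
This is an explicit convex combination of at most $n+1$ grid values.

The map $\hat G$ is monotone and within $h$ of $G$. For $0\le c\le1$, writing $z_u=h\lfloor x/h+u\mathbf 1\rfloor$,
$$\hat G(x+ch\mathbf 1)-\hat G(x)=\int_0^c\big(G(z_u+h\mathbf 1)-G(z_u)\big)\,du\le ch\mathbf 1 .$$
Hence $\hat G(x+t\mathbf 1)\le\hat G(x)+t\mathbf 1$ for all $t\ge0$, so $\hat G$ is nonexpansive.

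Let $f$ be the computed approximation of $G$ on the grid, with values in the cube and error at most $h^2/(2n)$. The floors for $x$ and $x'$ differ on a set of $u$ of measure at most $n\|x-x'\|/h$. So $\hat f-\hat G$ is $h$-Lipschitz.

Therefore $(1-h)\hat f$ is an exactly computable $(1-h^2)$-contraction of the cube, within $3h$ of $G$. Apply Fact A with accuracy $h$ and round to the grid. The residual under $G$ is at most $6h$. ∎

**Lemma 2.2.** Given sparse numbers $c_1,\dots,c_k$, one can compute in polynomial time binary integers $c'_1,\dots,c'_k$ such that $\sum b_jc_j$ and $\sum b_jc'_j$ have the same sign for all $b\in\{0,\pm1\}^k$.

*Proof.* Suppose there are $M$ terms in total. Sort their exponents, shrink every gap larger than $\lceil\log_2M\rceil+1$ to that size, and shift the least exponent to $0$. The shrunken gaps separate the terms into groups, and each group has been scaled by a positive factor. Both before and after the change, the highest group with a nonzero contribution outweighs all lower terms together. ∎

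Finally, recall the structure of the transportation polytope. A coupling is a vertex exactly when its support is a forest in the bipartite graph on two copies of $S$. A forest determines at most one coupling, and each of its entries has the form $\mu(S_1)-\nu(S_2)$. So positive entries of vertices are at least $p$. Moreover, the list of vertex supports depends only on the signs of the numbers $\mu(S_1)-\nu(S_2)$.

## 3. Doubly logarithmic dependence on the contraction gap

Let $|V|=n\ge1$ and $W=V\cup\{\bot,\top\}$. We extend each $x\in\mathbb R^V$ to $W$ by $x_\bot=0$ and $x_\top=1$.

A *mean* is a monotone function $A:\mathbb R^W\to\mathbb R$ such that $A(ay+b\mathbf 1)=aA(y)+b$ for all $a\ge0$ and $b\in\mathbb R$. A mean is nonexpansive and satisfies $\min y\le A(y)\le\max y$.

**Theorem 4.** Let $A_i$, for $i\in V$, be means, and let $\gamma=2^{-g}$ for an integer $g\ge2$. Put
$$H_i(y)=(1-2\gamma)A_i(y)+\gamma y_\bot+\gamma y_\top ,$$
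and let $v\in[\gamma,1-\gamma]^V$ be the unique solution of $v_i=H_i(v)$ for all $i\in V$. Suppose we have an oracle for the sign of $H_i$ at floating-point vectors. Then floating-point numbers $y_i$ with $|y_i-v_i|\le\varepsilon v_i$ can be computed in time $\mathrm{poly}(n,\log g,\log(1/\varepsilon))$.

The gaps between the coordinates of $v$ occupy only $O(n)$ orders of magnitude, but we do not know which ones. We collapse most orders of magnitude by a nonlinear change of the *differences* of coordinates, which preserves nonexpansiveness. Solving the collapsed system either approximates $v$ or advances a binary search for one of the relevant magnitudes.

### 3.1 Collapsing scales

Put $m=n+1$. Let $\theta$ be the largest power of two with $\theta\le\varepsilon/(100m)$, and let $B$ be the least power of two with $B\ge16m/\theta$. Put
$$K=g+1,\qquad\iota=2B^{-K}\le\gamma\theta/16 .$$
The *level* $e(t)$ of $t>0$ is the integer with $B^{-e(t)-1}<t\le B^{-e(t)}$.

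The algorithm maintains a partition of $\mathbb Z$ into intervals, called *blocks*. Initially $\{2,\dots,g\}$ is one block and all other blocks are singletons. Blocks are only ever split.

Number the current blocks in increasing order as $I_\ell$, $\ell\in\mathbb Z$, with $I_0=\{0\}$. Define $T$ by $I_T=\{K\}$, and put $\eta=B^{-T-2}$. For positive arguments define
$$\psi(s)=B^{\ell-\min I_\ell}\,s\quad\text{if }e(s)=\ell,\qquad\qquad\chi(t)=B^{k-\ell}\,t\quad\text{if }e(t)=k\in I_\ell .$$
Extend $\psi$ to an odd function. It maps level $\ell$ increasingly onto level $\min I_\ell$, so it is strictly increasing. The map $\chi$ sends each level in $I_\ell$ to level $\ell$. It is used only in the analysis.

Applying $\psi$ coordinatewise on $W$, define for $x\in[0,1]^V$
$$G(x)_i=\sup\{t\in\mathbb R:\ H_i(\psi(x-t\mathbf 1))\ge0\}.$$
The quantity $H_i(\psi(x-t\mathbf 1))$ is strictly decreasing in $t$, nonnegative at $t=0$, and negative for $t>1$. So $G$ maps the cube to itself, and it is monotone. If $\|x-x'\|\le c$, then $x-t\mathbf 1\le x'-(t-c)\mathbf 1$, so $G(x)_i\le G(x')_i+c$. Thus $G$ is nonexpansive. We can approximate it at dyadic points by bisection on $t$, using the sign oracle.

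### 3.2 The algorithm

Perform $6m\lceil\log_2g\rceil+1$ rounds of the following steps.

1. Use Lemma 2.1 to find $x$ with $\|G(x)-x\|\le\eta$.
2. Record the vector $(\psi(x_i))_{i\in V}$.
3. The *test numbers* are $x_i$ and $x_j-x_i\pm2\eta$, for $i\in V$ and $j\in W$. Simultaneously bisect every nonsingleton block $I_\ell$ such that $|\ell-e(|s|)|\le2$ for some nonzero test number $s$.

Output the coordinatewise median of the recorded vectors.

Each round adds $O(n^2)$ blocks. Hence $T=O(n^3\log g)$ and $\log(1/\eta)=O(T\log B)$. All oracle arguments are floating-point numbers of polynomial description length. This proves the time bound.

### 3.3 Correctness

Let $\Delta_1,\dots,\Delta_r$, with $r\le m$, be the gaps between consecutive distinct values of $(v_j)_{j\in W}$, listed from the bottom. They sum to $1$.

Call an integer *critical* if it is within $1$ of some $e(\Delta_a)$. Call $s$ *safe* if $s=0$, or if no nonsingleton block $I_\ell$ with $|\ell-e(|s|)|\le2$ contains a critical integer. A round is *good* if all its test numbers are safe.

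Every other round bisects a block containing a critical integer. There are at most $3m$ critical integers, and the block containing a given integer is bisected at most $\lceil\log_2g\rceil$ times. So a majority of the rounds are good. It suffices to prove that each good round records an accurate vector.

**Lemma 3.1.** Let $J\subseteq\{1,\dots,r\}$, $t=\sum_{a\in J}\Delta_a$ and $\tilde t=\sum_{a\in J}\chi(\Delta_a)$. Let $w\in[1/2,2]$ and let $s$ be safe.

(a) If $s\ge w\tilde t-2\eta$, then $\psi(s)\ge(1-\theta)wt-\iota$.

(b) If $s\le w\tilde t+2\eta$, then $\psi(s)\le(1+\theta)wt+\iota$.

Moreover, $\big|\sum_{a=1}^r\chi(\Delta_a)-1\big|\le\theta$.

*Proof.* If $J\neq\emptyset$, let $k=\min_{a\in J}e(\Delta_a)$ and let $I_\ell$ be the block containing $k$. Then
$$B^{-k-1}<t\le mB^{-k},\qquad B^{-\ell-1}<\tilde t\le mB^{-\ell}.$$

*Case 0: $J=\emptyset$ or $\ell>T$.* Here $wt\le B^{-K}$ and $w\tilde t+2\eta\le B^{-T}$. Also $\psi(B^{-T})=B^{-K}$. In (a) we get $\psi(s)\ge-B^{-K}\ge wt-\iota$. In (b) we get $\psi(s)\le B^{-K}\le\iota$.

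In the remaining cases $\ell\le T$, so $2\eta\le(4/B)w\tilde t$. Consequently both numbers $w\tilde t\pm2\eta$ are positive, with levels in $\{\ell-1,\ell,\ell+1\}$.

*Case 1: $\{k-1\}$, $\{k\}$ and $\{k+1\}$ are all blocks.* On levels $\ell-1,\ell,\ell+1$, the map $\psi$ is multiplication by $B^{\ell-k}$. A gap of level $k$ or $k+1$ satisfies $B^{\ell-k}\chi(\Delta_a)=\Delta_a$. For every other $a\in J$, both sides of this equation lie in $[0,B^{-k-2}]$. Hence
$$|B^{\ell-k}\tilde t-t|\le(m/B)\,t.\tag{1}$$
It follows that
$$\psi(w\tilde t-2\eta)\ge(1-4/B)(1-m/B)\,wt\ge(1-\theta)wt,$$
and likewise $\psi(w\tilde t+2\eta)\le(1+\theta)wt$. Monotonicity of $\psi$ gives (a) and (b).

*Case 2: one of the critical integers $k-1,k,k+1$ lies in a nonsingleton block.* That block has index $\ell-1$, $\ell$ or $\ell+1$. Since $s$ is safe, a positive $s$ has none of these three levels.

In (a), $s$ is positive and $e(s)\le\ell+1$, so $e(s)\le\ell-2$. Then $\psi(s)$ has level at most $k-2$, and $\psi(s)>B^{-k+1}\ge wt$.

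In (b), we may assume $s>0$. Then $e(s)\ge\ell-1$, so $e(s)\ge\ell+2$. Hence $\psi(s)\le B^{-k-2}\le wt$.

For the last assertion, take all the gaps. The largest is at least $1/m>1/B$, so $k=\ell=0$. Since $\{-1\},\{0\},\{1\}$ are blocks, (1) applies. ∎

**Lemma 3.2.** In a good round, $|\psi(x_i)-v_i|\le\varepsilon v_i$ for all $i\in V$.

*Proof.* Since $|G(x)_i-x_i|\le\eta$, we have
$$H_i\big(\psi(x-(x_i+2\eta)\mathbf 1)\big)<0\le H_i\big(\psi(x-(x_i-2\eta)\mathbf 1)\big).\tag{2}$$

Put $\rho=1+8\theta$. Define the rank $l(j)$ by $v_j=\sum_{a\le l(j)}\Delta_a$, and for $j\in W$ put
$$h^-_j=\sum_{a\le l(j)}\rho^{\,a-r-1}\chi(\Delta_a),\qquad h^+_j=\sum_{a\le l(j)}\rho^{\,r+1-a}\chi(\Delta_a).$$
All these weights lie in $[\rho^{-m},\rho^m]\subseteq[1/2,2]$. We claim that $h^-\le x\le h^+$.

The claim holds at $\bot$. It holds at $\top$ because $h^-_\top\le(1+\theta)/\rho\le1\le\rho(1-\theta)\le h^+_\top$.

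We record two sets of inequalities. First,
$$(1-\theta)\rho\ge(1+3\theta)(1+\theta),\qquad1+\theta\le(1+3\theta)(1-\theta).\tag{3}$$
Second, fix $i\in V$ and put $u=v-v_i\mathbf 1\in\mathbb R^W$. Then $H_i(u)=0$ and $|u_\bot|+|u_\top|=1$. By monotonicity of $A_i$,
$$H_i(u+\theta|u|)\ge\gamma\theta,\qquad H_i(u-\theta|u|)\le-\gamma\theta.\tag{4}$$

Suppose that $h^--x$ has a positive maximum, attained at $i\in V$. Then for all $j\in W$,
$$s_j:=x_j-x_i-2\eta\ \ge\ h^-_j-h^-_i-2\eta .$$
Let $w$ be the weight in $h^-$ of the gap just below $v_i$. Gaps below $v_i$ have weight at most $w$, and gaps above have weight at least $\rho w$.

Apply Lemma 3.1 to the gaps between $v_i$ and $v_j$. If $u_j\ge0$, part (a) gives $\psi(s_j)\ge(1-\theta)\rho wu_j-\iota$. If $u_j<0$, part (b) applied to $-s_j$ gives $\psi(s_j)\ge(1+\theta)wu_j-\iota$. By (3), in both cases
$$\psi(s_j)\ge(1+3\theta)\,w\,(u_j+\theta|u_j|)-\iota .$$
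Since $H_i$ is a mean, (4) yields $H_i(\psi(s))\ge\gamma\theta/2-\iota>0$. This contradicts (2).

Now suppose that $x-h^+$ has a positive maximum, attained at $i\in V$. Then
$$s_j:=x_j-x_i+2\eta\ \le\ h^+_j-h^+_i+2\eta .$$
Let $w$ be the weight in $h^+$ of the gap just above $v_i$. Gaps above have weight at most $w$, and gaps below have weight at least $\rho w$. Use part (b) for $u_j\ge0$, and part (a) applied to $-s_j$ for $u_j<0$. With (3), this gives
$$\psi(s_j)\le(1+3\theta)\,w\,(u_j-\theta|u_j|)+\iota .$$
So $H_i(\psi(s))\le-\gamma\theta/2+\iota<0$, again contradicting (2). The claim follows.

Finally, let $J$ consist of the gaps below $v_i$. The claim gives $\rho^{-m}\tilde t\le x_i\le\rho^m\tilde t$. Since $x_i$ is safe,
$$(1-\theta)\rho^{-m}v_i-\iota\le\psi(x_i)\le(1+\theta)\rho^mv_i+\iota .$$
We have $\iota\le\theta v_i$ and $\rho^m\le\exp(0.08\,\varepsilon)$, which proves the lemma. ∎

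This completes the proof of Theorem 4.

## 4. The bisimilarity game: Theorems 3 and 1(a)

Let $V$ be the set of pairs of states with equal labels, so $n\le N^2$. Identify every other pair with $\top$. We use the standard game for $d$ [BW], without constructing it.

A *challenge* $a$ at $i=(s,t)$ is a choice of one side and of a transition on that side. A *response* is a transition on the other side. Together they determine $(\mu,\nu)\in\delta(s)\times\delta(t)$. A *move* for $a$ is a response together with a vertex $\omega$ of $\Omega(\mu,\nu)$.

Max chooses a challenge and Min chooses a move. Play then goes to $(u,v)$ with probability $\lambda\omega(u,v)$ and to $\bot$ with probability $1-\lambda$. Max wants to reach $\top$. Define
$$f_a(y)=(1-\lambda)y_\bot+\lambda\min_{\text{moves for }a}\sum_{u,v}\omega(u,v)\,y_{(u,v)},\qquad F_i(y)=\max_{a\text{ at }i}f_a(y).$$
Each $F_i$ is a mean and can be evaluated by solving polynomially many transportation problems. The least fixed point of $F$ on $[0,1]^V$ is $d$. By Fact D,
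$$d_i=\max_\sigma\min_\tau v_i^{\sigma,\tau},$$
where $v^{\sigma,\tau}$ gives the probabilities of reaching $\top$ under the positional strategies $\sigma,\tau$. We call such a pair of strategies a *profile*.

We also need restricted games. An *item* is a challenge, or a triple consisting of a challenge, a response and a cell $(u,v)$. A set $X$ of items allows the challenges it contains, and the moves all of whose positive cells it contains. Call $X$ *admissible* if every $i$ has an allowed challenge and every allowed challenge has an allowed move.

Write $F^X$ and $d^X$ for the operator and the value of the restricted game. Forbidding cells selects a face of the coupling polytope, so $F^X$ is again evaluated by transportation problems.

**Lemma 4.1.** Fix a profile $\pi$. Every positive $v^\pi_i$ is at least $(\lambda p)^n$. The expected time spent in $U=\{i\in V:v_i^\pi>0\}$ is at most
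$$R_0=\min\{np^{-n},\,1/(1-\lambda)\}.$$

*Proof.* From each $i\in U$ there is a path to $\top$ of length at most $n$, along coupling entries that are at least $p$. This gives the first claim.

Regard each step as a draw from the coupling, followed by a jump to $\bot$ with probability $1-\lambda$. The draws follow the path with probability at least $p^n$. In that event, play leaves $U$ within $n$ steps, and it can never return. This gives the bound $np^{-n}$. The other bound comes from the jumps to $\bot$. ∎

**Proof of Theorem 3.** We prove the statement for every admissible restriction $d^X$.

Let $D\le2^E$ be the common denominator, where $E$ has polynomial length. Since $p,\lambda\ge1/D$, the number $\zeta=2^{-2nE}$ is a lower bound for every positive $d^X_i$, and $R_0\le n/\zeta$. Choose the largest powers of two satisfying
$$\beta\le\varepsilon\zeta^2/(8n),\qquad\gamma\le\beta\varepsilon\zeta/8 .$$
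Their exponents have polynomial length.

Take $A_i(y)=(1-\beta)F^X_i(y)+\beta y_\bot$. This adds a jump to $\bot$ with probability $\beta$ at each step. By Lemma 4.1 it changes every $v^\pi_i$, and hence the value, by at most $\beta R_0$.

On the cube, $A$ is a $(1-\beta)$-contraction and differs from the map $H$ of Theorem 4 by at most $\gamma$. So the fixed point $v$ of $H$ satisfies
$$\|v-d^X\|\le\beta R_0+\gamma/\beta\le\varepsilon\zeta/4 .$$
Apply Theorem 4 with accuracy $\varepsilon/2$, and replace outputs below $\zeta/2$ by zero. This identifies the zero entries of $d^X$ exactly and approximates the others to relative error $\varepsilon$.

It remains to implement the sign oracle. After multiplying the marginals by $D$, each transportation problem has sparse marginals and sparse costs. Apply Lemma 2.2 to the marginals and, separately, to the costs. Find an optimal vertex of the resulting ordinary linear program in polynomial time.

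The two problems have the same vertex supports. A vertex is optimal exactly when its residual graph has no negative cycle. This depends only on its support and on signs of $\{0,\pm1\}$-combinations of costs. So the support we found is optimal for the original problem.

Its entries and its cost are sparse numbers of polynomial description length. We compare these costs by Lemma 2.2, obtain $D^2H_i(y)$ as a sparse number, and read off its sign. ∎

**Proof of Theorem 1(a).** Here we can take $\log_2D\le L$. The positive entries of $d$ solve the nonsingular linear system of an optimal profile. After multiplication by $D^2$, this system is integral and its rows have $\ell_1$-norm at most $2D^2$. So the entries of $d$ have denominators at most $Q=(2D^2)^n$. Apply Theorem 3 with $\varepsilon=1/(4Q^2)$ and recover them by continued fractions. ∎

An optimal coupling structure in the sense of [B+] is then obtained from $d$ by the local minimizations in [B+, Section 5].

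## 5. Strongly polynomial approximation: Theorem 2

We replace the input by a sparse instance whose description has length $\mathrm{poly}(N,\log(1/\varepsilon))$. We find a suitable profile of that instance and evaluate it on the original data. In this section, "polynomial" refers to $N$ and $\log(1/\varepsilon)$ unless stated otherwise.

### 5.1 The Frank–Tardos decomposition

The following is the decomposition of [FT]. We include the proof to show that sign queries suffice.

**Lemma 5.1.** Let $C\ge4$ be an integer. Let $0\ne w\in\mathbb R^s$ be accessible through the signs of integer linear forms. In time $\mathrm{poly}(s,\log C)$ one can find nonzero vectors $u_1,\dots,u_r\in\mathbb Z^s$, with $r\le s$, and positive numbers $\alpha_k$, given as rational linear forms in $w$, such that
$$w=\sum_k\alpha_ku_k,\qquad\alpha_{k+1}\|u_{k+1}\|\le\alpha_k/C .$$
Moreover, let $w'=\sum_k\alpha'_ku_k$, where the $\alpha'_k$ are positive and satisfy
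$$\alpha'_{k+1}\|u_{k+1}\|\le2\alpha'_k/C.\tag{5}$$
If $b\in\mathbb Z^s$ and $k$ is the first index with $b\cdot u_k\neq0$, then
$$b\cdot w'=\alpha'_k\,(b\cdot u_k)(1+\zeta)\quad\text{with }|\zeta|\le4\|b\|_1/C.\tag{6}$$
In particular, $b\cdot w$ and $b\cdot w'$ have the same sign whenever $\|b\|_1<C/4$.

*Proof.* Start with $w^1=w$. Given $w^k\ne0$, put $M_k=\|w^k\|$. Approximate $w^k/M_k$ by bisection to within $1/(2CQ)$, where $Q=2^{s^2}(2C)^s$. Fact C then gives $q\le Q$ and $u_k$ with $\|qw^k/M_k-u_k\|\le1/C$.

Put $\alpha_k=M_k/q$ and $w^{k+1}=w^k-\alpha_ku_k$. By integrality, $\|u_k\|=q$, zero coordinates stay zero, and a largest coordinate becomes zero. So there are at most $s$ steps, and $\alpha_{k+1}\|u_{k+1}\|=M_{k+1}\le\alpha_k/C$. Each step adds $O(\log Q)$ bits to the coefficients of the linear forms.

For (6), the terms after index $k$ contribute at most $\|b\|_1\alpha'_k\sum_{j\ge1}(2/C)^j$ in absolute value, while $|b\cdot u_k|\ge1$. If there is no such $k$, both forms vanish. ∎

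### 5.2 The sparse instance

Let $w\in[0,1]^s$ list the number $1$, the discount $\lambda$, and all transition probabilities. Put
$$\xi=\varepsilon/3,\qquad Z=(N^2+1)^{2n},\qquad\varphi=\xi/(10Z),\qquad C=\lceil1000ns/\varphi\rceil .$$
Apply Lemma 5.1 to $w$; note that every $\alpha_k\le1$. Put $\Gamma=(s\max_k\|u_k\|)^{4n}$, and let $\Lambda$ be the least power of two with $\Lambda\ge8C\Gamma/\varphi$. Write $\alpha^c=\prod_k\alpha_k^{c_k}$.

**Lemma 5.2.** With polynomially many operations one can find positive floating-point numbers $\tilde\alpha_k$, of polynomial description length, with the following property. For every integer vector $c$ with $\|c\|_1\le8n$, the numbers $\alpha^c$ and $\tilde\alpha^c$ are within a factor $\exp(\varphi/8)$ of each other, or are both at least $\Lambda$, or are both at most $1/\Lambda$.

On rational input, the intermediate numbers have length $\mathrm{poly}(L,\log(1/\varepsilon))$.

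*Proof.* Put $J=\lceil32/\varphi\rceil$ and $E=\log_2\Lambda+1$. Apply Lemma 5.1 to the vector $(1,\log_2\alpha_1,\dots,\log_2\alpha_r)$, with parameter $5J(8n+E)$.

No logarithm is computed. A sign query compares a monomial $2^{c_0}\alpha^c$ with $1$. Its exponents have at most $q$ bits, for a polynomial bound $q$ known in advance, so repeated squaring answers it.

Choose rational coefficients of polynomial length satisfying (5), and rescale the resulting vector to the form $(1,e_1,\dots,e_r)$. By sign preservation, $\log_2\alpha^c$ and $c\cdot e$ compare in the same way with every multiple of $1/J$ in $[-E,E]$. So they differ by at most $1/J$, or are both at least $E$, or are both at most $-E$.

Let $\tilde\alpha_k$ be a floating-point number within a factor $\exp(\varphi/(128n))$ of $2^{e_k}$. The stated property follows.

Repeated squaring could create long rationals, so we run a test first. Compute $2^{-2^j}$ for $j=0,1,\dots,q$, and stop as soon as it is smaller than $\min_k\alpha_k$.

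- If this happens, use the stored squares to find the binary exponent of each $\alpha_k$, and use bisection to find its leading digits. Take $\tilde\alpha_k$ within a factor $\exp(\varphi/(128n))$ of $\alpha_k$ itself. The property is then immediate.
- Otherwise, use the procedure above. On rational input, some $\alpha_k$ now has length at least $2^q$. Hence $2^q\le\mathrm{poly}(L,\log(1/\varepsilon))$, and all the monomials have length $\mathrm{poly}(L,\log(1/\varepsilon))$. ∎

Since $\Lambda\ge C\max_k\|u_k\|$, Lemma 5.2 applied to the ratios $\alpha_{k+1}/\alpha_k$ shows that $\tilde\alpha$ satisfies (5). Put $\tilde w=\sum_k\tilde\alpha_ku_k$. Every $\{0,\pm1\}$-form has the same sign at $w$ and at $\tilde w$.

It follows that $\tilde w/\tilde w_1$ describes a valid automaton and discount. They have the same vertex supports and the same profiles as the original, and each profile has the same graph. Scaling $\tilde w$ by a power of two gives an input for Theorem 3 of polynomial description length. We mark its quantities with a tilde.

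**Lemma 5.3.** Let $\pi,\pi'$ be profiles and let $1\le t\le2$. If $\tilde v_i^\pi\le t\,\tilde v_i^{\pi'}$, then $v_i^\pi\le t(1+\xi)\,v_i^{\pi'}$.

*Proof.* Zero probabilities agree in the two instances, so assume that all four are positive.

Give each positive coupling cell its own edge. Every edge probability is a product of two positive $\{0,\pm1\}$-forms in $w$, namely $\lambda\cdot\omega(u,v)$ or $(1-\lambda)\cdot1$. By Fact E,
$$v_i^\pi/v_i^{\pi'}=P/Q,$$
where $P$ and $Q$ are sums of at most $Z$ terms. All terms are products of the same number, at most $4n$, of positive forms. The same expression at $\tilde w$ gives the ratio in the sparse instance, because the powers of $\tilde w_1$ cancel.

Among all terms of $P$ and $Q$, let $Y$ be one whose value $\tilde Y$ at $\tilde w$ is largest. Let $X$ be any term. By (6) and the choice of $C$, there are $a\in[1/\Gamma,\Gamma]$ and $c$ with $\|c\|_1\le8n$ such that:

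- $X/Y$ is within a factor $\exp(\varphi/8)$ of $a\alpha^c$;
- $\tilde X/\tilde Y$ is within a factor $\exp(\varphi/8)$ of $a\tilde\alpha^c$.

Since $\tilde X/\tilde Y\le1$, the second alternative of Lemma 5.2 is impossible. In the first alternative, the two ratios are within a factor $\exp(3\varphi/8)$. In the third, both are at most $2\Gamma/\Lambda$. In either case
$$|X/Y-\tilde X/\tilde Y|\le\varphi .$$

Thus $P/Y$ and $Q/Y$ differ from their sparse counterparts by at most $Z\varphi=\xi/10$. Also $\tilde Q/\tilde Y\ge1/2$, because $\tilde P\le2\tilde Q$ and $\max(\tilde P,\tilde Q)\ge\tilde Y$. Therefore
$$\frac PQ\le t\,\frac{1+\xi/5}{1-\xi/5}\le t(1+\xi).\qquad∎$$

### 5.3 Proof of Theorem 2

We first find a profile of the sparse instance whose value is close to $\tilde d$. Let $M=\mathrm{poly}(N)$ be the number of items, and put $\varepsilon'=\xi/(8M)$. For each admissible $X$, Section 4 computes a vector $y^X$ within a factor $1+\varepsilon'$ of $\tilde d^X$.

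Start with the set of all items. While some single deletion leaves an admissible set, delete an item such that the new set $X'$ is admissible and $y^{X'}$ is within a factor $(1+\varepsilon')^2$ of $y^X$.

To see that such an item exists, take optimal strategies for $X$. There are three cases.

- If an allowed challenge is unused by Max's strategy, deleting it preserves the value.
- Otherwise, if an allowed triple is unused by Min's strategy, deleting it preserves the value.
- Otherwise, $X$ consists of one challenge at each $i$ and the support of one move for it. A forest determines at most one coupling, so no deletion is admissible.

The procedure therefore ends, after at most $M$ steps, at a profile $\pi$. (Min's moves at unused challenges are irrelevant.) Each step changes the true value by a factor of at most $(1+\varepsilon')^4$. So $\tilde v^\pi$ is within a factor $(1+\varepsilon')^{4M}\le1+\xi$ of $\tilde d$.

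Let $\sigma,\tau$ be optimal in the original game, and let $\tilde\sigma,\tilde\tau$ be optimal in the sparse game. Then
$$\tilde v^\pi\le(1+\xi)\tilde d\le(1+\xi)\tilde v^{\tilde\sigma,\tau},\qquad\tilde v^{\sigma,\tilde\tau}\le\tilde d\le(1+\xi)\tilde v^\pi .$$
Lemma 5.3 gives
$$v^\pi\le(1+\xi)^2v^{\tilde\sigma,\tau}\le(1+\varepsilon)d,\qquad d\le v^{\sigma,\tilde\tau}\le(1+\varepsilon)v^\pi .$$

Finally, compute the couplings of $\pi$ from their supports on the original data, and output $v^\pi$ by Gaussian elimination. This step is strongly polynomial [Ed]. Apart from it and the construction of the sparse instance, the algorithm is a bit computation of polynomial length. ∎

## 6. Exact computation on real input: Theorem 1(b)

We combine Lemma 2.1 with an elimination argument in the style of Ye [Ye] and [HMZ].

**Proper strategies.** Define the *attractor* of a set of challenges as follows. Start with $U=\{\top\}$. While some $i\in V\setminus U$ has a challenge $a$ in the set with $f_a(\mathbf 1_U)>0$, add $i$ to $U$ and record $a$.

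In the game restricted to these challenges, the recorded choices reach $\top$ with positive probability from $U$, against every strategy. Outside $U$, Min can avoid $U$ forever. So the attractor is exactly the set where the value is positive.

Use this to find the pairs with $d_i=0$, and identify them with $\bot$. We may now assume that $d>0$ on $V$.

Call a strategy $\sigma$ of Max *proper* if its attractor contains $V$. The attractor of all challenges supplies a proper strategy. An optimal strategy $\sigma^*$ is also proper.

Write $F^\sigma_i=f_{\sigma(i)}$, and let $v^\sigma\le d$ be the least fixed point of $F^\sigma$. Suppose for now that we know a power of two $R\ge R_0$. For proper $\sigma$, vectors $x,y\in\mathbb R^V$ and $c,c'\ge0$, we have
$$x\le F^\sigma(x)+c\mathbf 1,\quad y\ge F^\sigma(y)-c'\mathbf 1\quad\Longrightarrow\quad x-y\le(c+c')R\,\mathbf 1.\tag{7}$$
Indeed, let $P$ be the transition matrix on $V$ of $\sigma$ and of the moves that are minimizing at $y$. Then $x-y\le P(x-y)+(c+c')\mathbf 1$, and $\sum_kP^k\mathbf 1\le R\mathbf 1$ by Lemma 4.1.

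In particular, $v^\sigma$ is the greatest solution of $x\le F^\sigma(x)$. By transportation duality, the constraint at $i$ says that for each response there are potentials $b,b'$ with
$$x_i\le\lambda(\mu\cdot b+\nu\cdot b'),\qquad b_u+b'_v\le x_{(u,v)}\quad\text{for all }u,v.$$
Maximizing $\sum_ix_i$ computes $v^\sigma$ with $\mathrm{poly}(N)$ operations, by Fact B. Fact B also evaluates each $f_a$.

**One iteration.** The *slack* of a challenge $a$ at $i$ is $d_i-f_a(d)\ge0$. Let $z(\sigma)$ be the largest slack of a challenge of $\sigma$. Note that $z(\sigma^*)=0$.

Given a proper $\sigma$, compute $\rho=\|F(v^\sigma)-v^\sigma\|$. If $\rho=0$, then $v^\sigma$ is a fixed point of $F$ lying below the least one. Hence $v^\sigma=d$, and we stop.

Otherwise, use $v^\sigma\le F(v^\sigma)\le d$, and apply (7) to $\sigma$ and to $\sigma^*$. This gives
$$\rho\le\|d-v^\sigma\|\le R\,z(\sigma),\qquad\|d-v^\sigma\|\le R\rho.\tag{8}$$

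Put $\beta=1/(16R^3)$. On the box $v^\sigma+[0,R\rho]^V$, consider the monotone $(1-\beta)$-contraction
$$G(x)=\min\{v^\sigma+R\rho\mathbf 1,\ (1-\beta)F(x)+\beta v^\sigma\}.$$
It preserves the order interval $[v^\sigma,d]$, on which the clipping has no effect. So its fixed point $x^*$ lies in that interval, and
$$F(x^*)-x^*=\beta\,(F(x^*)-v^\sigma)\le\beta R\rho\,\mathbf 1 .$$
By (7) for $\sigma^*$, we get $\|d-x^*\|\le\beta R^2\rho=\rho/(16R)$.

Rescale the box to the unit cube and apply Lemma 2.1, obtaining dyadic approximations by bisection. With $\mathrm{poly}(N,\log R)$ operations we find $x$ with $\|G(x)-x\|\le\beta\rho/(16R)$. Hence
$$\|x-d\|\le\eta:=\rho/(8R).$$

Keep the challenges $a$ at $i$ that satisfy $f_a(x)\ge x_i-2\eta$. They include all challenges of slack zero, so their attractor contains $V$ and records a proper strategy $\sigma'$. Each kept challenge has slack at most $4\eta$. By (8),
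$$z(\sigma')\le\rho/(2R)<z(\sigma).$$
The function $z$ takes at most as many values as there are challenges. So this number bounds the number of iterations.

**Unknown $R$.** Try $R=2,4,16,\dots$, squaring each time. Abandon an attempt if an attractor fails to contain $V$ or the iteration bound is exceeded. For every $R$, the map $G$ is a contraction of its box and the stopping test is sound. An attempt succeeds as soon as $R\ge R_0$. Since $\log R_0\le\log n+n\log\kappa$, Theorem 1(b) follows. ∎

## 7. A by-product for concurrent games

Theorem 4 also has consequences for ordinary binary input. In concurrent stochastic games, approaching the undiscounted value can require a doubly exponentially small stopping probability. A direct use of Fact A then gives only an exponential bound. The best approximation bounds that we know of are in FNP with an NP oracle [FM, BIT].

**Corollary 5.** The limiting-average value of a finite two-player zero-sum concurrent stochastic game with rational data can be approximated within $\varepsilon$ in time polynomial in its length and in $\log(1/\varepsilon)$.

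Write $\operatorname{val}$ for the value of a matrix game in which the row player maximizes.

**Lemma 7.1.** Given a matrix $M$ with sparse entries and $\vartheta\in(0,1)$, one can certify one of the statements $\operatorname{val}(M)\le0$ and $\operatorname{val}(M+\vartheta|M|)\ge0$. The time is polynomial in the description length and in $\log(1/\vartheta)$.

*Proof.* A zero column gives the first statement, so assume there is none. Let $M$ have $k$ rows, and let $\vartheta'$ be the largest power of two with $\vartheta'\le\vartheta/(2k)$. For a positive vector $b$, define
$$T_a(b)=\max\{x_a:\ 0\le x\le b,\ \ x^{\mathsf T}M\ge-\vartheta'\,b^{\mathsf T}|M|\}.$$
The map $T$ is monotone and positively homogeneous, and $\vartheta'b\le T(b)\le b$. So $\Phi(y)=\log_2T(2^y)$ is monotone and nonexpansive.

We can approximate $\Phi$ in polynomial time. Use the variables $x_a/b_a$, divide each constraint by the corresponding entry of $b^{\mathsf T}|M|$, and round the coefficients to within $\iota$. Scaling a feasible point by $\vartheta'/(\vartheta'+k\iota)$ restores feasibility in either direction. Hence the optimum changes by a factor of at most $1+k\iota/\vartheta'$.

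If $T(b)\ge b/2$, then the average $x$ of the $k$ maximizers satisfies $x\ge b/(2k)$. Therefore $x^{\mathsf T}(M+\vartheta|M|)\ge0$, which proves the second statement.

Suppose that $\operatorname{val}(M)>0$. By Cramer's rule there is $x^*\in[2^{-E},1]^k$ with $x^{*\mathsf T}M\ge0$, for a computable $E$ of polynomial length. Then $T(x^*)=x^*$.

Put $c=1/(4E)$. The contraction $(1-c)\Phi$ preserves the box $[(\log_2\vartheta')/c,\,0]^k$. Its iterates from $\log_2x^*$ increase, so its fixed point satisfies $y^*\ge\log_2x^*$. Hence
$$\Phi(y^*)-y^*=c\,\Phi(y^*)\ge-\tfrac14\mathbf 1 .$$

The algorithm uses Lemma 2.1 to find $y$ within $1/8$ of $y^*$, and evaluates $\Phi(y)-y$ to within $1/4$. If all computed entries are at least $-3/4$, then $T(2^y)\ge2^y/2$ and the second statement holds. This test always succeeds when $\operatorname{val}(M)>0$, so its failure proves the first statement. ∎

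*Proof of Corollary 5.* Normalize the rewards $r_{iab}$ to $[0,1]$, and let $P_{iab}$ be the transition distributions. The normalized discounted value $v_\beta$ is the fixed point of the means
$$A_i(y)=\operatorname{val}\big[(1-\beta)P_{iab}\cdot y+\beta r_{iab}\,y_\top+\beta(1-r_{iab})\,y_\bot\big]_{a,b}.$$
It converges to the limiting-average value as $\beta\to0$ [BK, MN].

Consider the set of $\beta_0\in(0,1)$ such that $\|v_\beta-v_{\beta'}\|\le\varepsilon/3$ for all $\beta,\beta'\in(0,\beta_0]$. It is a nonempty initial interval, defined by a universal formula of polynomial size and bounded degree. By quantifier elimination [BPR, Chapter 14], its right endpoint is a root of a nonzero integer polynomial whose coefficients have $2^{\mathrm{poly}}$ bits. So that endpoint is at least $2^{-2^{\mathrm{poly}}}$.

Choose a power of two $\beta$ below this bound, and a power of two $\gamma\le\beta\varepsilon/3$, both with exponents of polynomial length. The vector $v$ of Theorem 4 is then within $2\varepsilon/3$ of the limiting value.

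The proof of Theorem 4 uses its oracle only to approximate $G(x)_i$ by bisection on $t\in[0,1]$. Put $z=\psi(x-t\mathbf 1)$. After clearing denominators, Lemma 7.1 certifies that $H_i(z)\le0$ or that $H_i(z+\vartheta|z|)\ge0$.

In the first case, $G(x)_i\le t$. In the second, note that $\psi(s)/s$ is nondecreasing for $s>0$, so $z+\vartheta|z|\le\psi(x-(t-\vartheta)\mathbf 1)$. Hence $G(x)_i\ge t-\vartheta$. Bisection therefore still approximates $G$ to the required precision, and the algorithm of Theorem 4 with accuracy $\varepsilon/3$ finishes the proof. ∎

## References

- [B+] G. Bacci, G. Bacci, K. G. Larsen, R. Mardare, Q. Tang, F. van Breugel. Computing probabilistic bisimilarity distances for probabilistic automata. *LMCS* 17(1), 2021. arXiv:1907.01768.
- [BIT] S. Bose, R. Ibsen-Jensen, P. Totzke. Bounded-memory strategies in partial-information games. LICS 2024.
- [BK] T. Bewley, E. Kohlberg. The asymptotic theory of stochastic games. *Math. Oper. Res.* 1, 1976.
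- [BPR] S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*, 2nd ed. Springer, 2006.
- [BW] F. van Breugel, J. Worrell. The complexity of computing a bisimilarity pseudometric on probabilistic automata. LNCS 8464, 2014.
- [CBW] D. Chen, F. van Breugel, J. Worrell. On the complexity of computing probabilistic bisimilarity. FoSSaCS 2012.
- [Co] A. Condon. The complexity of stochastic games. *Inf. Comput.* 96, 1992.
- [DCPP] Y. Deng, T. Chothia, C. Palamidessi, J. Pang. Metrics for action-labelled quantitative transition systems. *ENTCS* 153, 2006.
- [Ed] J. Edmonds. Systems of distinct representatives and linear algebra. *J. Res. Nat. Bur. Standards* 71B, 1967.
- [Fe] J. Fearnley. How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time. arXiv:2612.02217.
- [FM] S. K. S. Frederiksen, P. B. Miltersen. Approximating the value of a concurrent reachability game in the polynomial time hierarchy. ISAAC 2013.
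- [FT] A. Frank, É. Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. *Combinatorica* 7, 1987.
- [Fu] H. Fu. Computing game metrics on Markov decision processes. ICALP 2012.
- [FW] M. Freidlin, A. Wentzell. *Random Perturbations of Dynamical Systems*. Springer.
- [HMZ] T. D. Hansen, P. B. Miltersen, U. Zwick. Strategy iteration is strongly polynomial for 2-player turn-based stochastic games with a constant discount factor. *J. ACM* 60, 2013.
- [LLL] A. K. Lenstra, H. W. Lenstra, L. Lovász. Factoring polynomials with rational coefficients. *Math. Ann.* 261, 1982.
- [LP] Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations. arXiv:2612.15390.
- [MN] J.-F. Mertens, A. Neyman. Stochastic games. *Int. J. Game Theory* 10, 1981.
- [O] OpenAI. Strongly polynomial linear programming. Preprint, 2026. Its results are quoted here from [Fe] and [LP].
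- [SF] A. Soleymani, G. Farina. A quasipolynomial algorithm for $\ell_\infty$ contractions. arXiv:2610.30122.
- [SP] M. Suilen, G. A. Pérez. On the complexity of robust Markov decision processes and bisimulation metrics. arXiv:2604.26748.
- [Ye] Y. Ye. The simplex and policy-iteration methods are strongly polynomial for the Markov decision problem with a fixed discount rate. *Math. Oper. Res.* 36, 2011.
- [ZY] H. Zhong, Y. Ye. Linear programming representations and strongly polynomial algorithms for robust Markov decision processes. arXiv:2610.02131.
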